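# Stability of the Geroch conjecture in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that a Riemannian $n$-torus with bounded volume, stable systole bounded below, and almost nonnegative scalar curvature is close to a flat torus once a region of small boundary area is removed. The closeness holds in $C^0$, in $W^{1,2}$, and in the measured Gromov–Hausdorff sense. It follows from a scale-invariant theorem that assumes only smallness of the negative part of the scalar curvature in $L^{n/2}$ and a conformally invariant non-degeneracy condition. No Ricci, entropy, isoperimetric or diameter bound is assumed.

## 1. Introduction

A metric on a torus with scalar curvature $R\ge0$ is flat [SY1, GL]. Gromov conjectured that this rigidity is stable: suitably normalized tori with $R\ge-\varepsilon$ should subconverge to flat tori, in some weak sense, as $\varepsilon\to0$ [Gr]. Sormani proposed a precise three-dimensional version, using intrinsic flat convergence and a lower bound on the area of minimal surfaces [So]. Kazaras and Xu disproved that version by constructing drawstrings, and asked which hypothesis and which topology give a correct statement [KX].

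### Previous results

The known stability theorems require substantial additional control of the geometry.

* Some treat special metrics, such as warped products [A+, KX], graphs [CKP] and conformally flat tori [Al].
* Some assume a lower Ricci bound (Honda–Ketterer–Mondello–Perales–Rigoni [H+], Bryden–Xie [BX]), integral Ricci and isoperimetric bounds (Allen–Bryden–Kazaras [ABK]), or almost Euclidean entropy (Lee–Naber–Neumayer [LNN]).
* The result closest to ours is that of Bryden and Chen [BC], for $n=3$. They prove Gromov–Hausdorff convergence after excision when the negative part of $R$ tends to zero in $L^2$. They assume bounds on the volume, both stable systoles, the Cheeger constant and a covering constant.

For the positive mass theorem, stability after excision is known without such extra assumptions. This is due to Dong and Song [DS] for $n=3$, and to Wang and Zhang [WZ] for all $n$. We prove the corresponding theorem for tori.

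### Results

Write $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ and $R^-=\max(-R,0)$. Norms of differentials are Hilbert–Schmidt norms. A *domain* is a compact $n$-dimensional submanifold with smooth, possibly empty, boundary. We write $|\cdot|$ for the volume of a region or the area of a hypersurface.

**Theorem 1.** *Let $n\ge3$. Let $(M_i,g_i)$ be closed spin $n$-manifolds, for example tori, with smooth maps $F_i:M_i\to\mathbb T^n$ of nonzero degree. Suppose that*
$$\int_{M_i}|dF_i|^n\,dv_{g_i}\le\Lambda,\qquad \|R^-_{g_i}\|_{L^{n/2}}\le\varepsilon_i,\qquad 0<\varepsilon_i\to0 .$$
*After passing to a subsequence, there are a flat torus $(T,g_T)$, numbers $\lambda_i>0$, connected domains $\Omega_i\subset M_i$, and diffeomorphisms $\Psi_i$ from $\Omega_i$ onto domains $K_i\subset T$ with the following properties.*

*(a) $|\partial K_i|\to0$ and $|T\setminus K_i|\to0$.*

*(b) The metrics $h_i=(\Psi_i)_*(\lambda_i^2g_i)$ satisfy*
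$$\sup_{K_i}|h_i-g_T|\to0,\qquad \int_{K_i}|\nabla^{g_T}h_i|^2\le C(n,\Lambda)\,\varepsilon_i .$$

*(c) The length metric $d_i$ of $(K_i,h_i)$ satisfies $\sup_{K_i\times K_i}|d_i-d_T|\to0$.*

*(d) $F_i\circ\Psi_i^{-1}$ is homotopic to the restriction of a fixed linear covering $T\to\mathbb T^n$.*

*In particular, $(\Omega_i,\lambda_i^2g_i)$ converges to $T$ in the measured Gromov–Hausdorff sense, and its boundary area tends to zero. The torus $T$ lies in a compact family depending only on $n$ and $\Lambda$.*

**Corollary 2.** *Let $g_i$ be metrics on the $n$-torus, $n\ge 3$, with volume at most $V$ and stable $1$-systole at least $\sigma>0$. Suppose that $\|R^-_{g_i}\|_{L^{n/2}}\to0$, as happens if $R_{g_i}\ge-1/i$. Then (a)–(d) hold along a subsequence with $\lambda_i=1$, for suitable maps $F_i$ and with a constant in (b) independent of $i$.*

*The systole bound may be replaced by the existence of maps $F_i$ to $\mathbb T^n$ of nonzero degree with $\|dF_i\|_{L^p}$ bounded, for some $p>n$. If the Cheeger constants are also bounded below, then $|M_i\setminus\Omega_i|\to0$.*

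Corollary 2 contains the main theorem of [BC]. We make four comments on the hypotheses.

1. Some non-degeneracy is needed. The product of a fixed non-flat $(n-1)$-torus with a shrinking circle has $\|R^-\|_{n/2}\to0$. For flat tori, our bound on $\int|dF|^n$ is equivalent to precompactness up to scale.
2. Splines, bubbles and drawstrings are allowed. For the drawstrings of [KX, §4], the identity map is bounded in every $W^{1,p}$, $p<\infty$, because its differential and the volume density are $O(\log\frac1r)$. So excision cannot be avoided. Bubbles show that the excised volume need not be small.
3. The condition $p>n$ is sharp. For $p=n$, a shrinking flat torus joined to a unit sphere by a thin Gromov–Lawson neck is a counterexample.
4. We do not claim that Sormani's minimal-area hypothesis implies our non-degeneracy condition.

### Method and credit

In the positive mass problem, the asymptotic end supplies a region that is known to be almost flat, together with injective coordinates on it. A closed manifold has no such region, and this causes two difficulties.

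First, eigenfunctions and harmonic spinors can concentrate on bubbles and carry no information about the torus. We overcome this with an integral form of the Geroch theorem. Let
$$S(g,f)=R_g+2\Delta f-|df|^2$$
be Perelman's weighted scalar curvature [P].

**Theorem 3.** *Let $(M^n,g)$ be closed and spin, $n\ge3$, and let $F$ be a smooth map of nonzero degree to a flat $n$-torus $T$. For all $f\in C^\infty(M)$ and $\kappa>0$,*
$$\int_M\exp\Big(\frac{|dF|^2}2-\frac{S(g,f)}{2\kappa}\Big)\,dv_g\ \ge\ c_n|T|,$$
*where $c_n>0$ depends only on $n$.*

Second, the almost flat region obtained from Theorem 3 is only immersed in a flat torus. It could a priori be a branched cover whose branch locus is hidden in the excised set. In §5 we exclude this by a spectral gap that holds at every scale.

The graph identity in §2 is a weighted form of the Schoen–Yau identity [SY2]. Wang and Zhang [WZ] use minimal graphs to control Hessians of coordinate functions. Iterated weighted graph deformations appear in [O1, O2]. The preprint [O2] also contains a logarithmic volume term like the one in Proposition 5, and a degree estimate, proved with singular $\mu$-bubbles, that is a close relative of Theorem 3. The excision strategy is that of [DS]. We prove what we need from this circle of ideas; the main new results are Theorem 1 and Corollary 2.

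Besides standard elliptic and spin theory, we use the Michael–Simon inequality [MS]. If an $n$-manifold is isometrically immersed in a Euclidean space of any dimension, with mean curvature vector $H$, then compactly supported Lipschitz functions satisfy
$$\|\varphi\|_{2n/(n-2)}^2\le C_n\int\big(|d\varphi|^2+|H|^2\varphi^2\big).\tag{1.1}$$

## 2. Graph deformations

Let $(M,g)$ be closed and $f\in C^\infty(M)$. Put $\operatorname{div}_fX=e^f\operatorname{div}(e^{-f}X)$, $\Delta_f=\operatorname{div}_f\nabla$ and $\operatorname{Ric}_f=\operatorname{Ric}+\nabla^2f$. Integration by parts and a direct computation give
$$\int S(g,f)\varphi^2\,dv_g\le\int\big(4|d\varphi|^2+R\varphi^2\big)dv_g,\tag{2.1}$$
$$S(g,f-2\log\phi)=S(g,f)-4\phi^{-1}\Delta_f\phi .\tag{2.2}$$

**Lemma 4.** *Let $\alpha$ be a smooth closed $1$-form and $\kappa>0$. There is $v\in C^\infty(M)$ such that $\beta=\alpha+dv$ and $W=\sqrt{1+|\beta|^2}$ satisfy*
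$$S(g+\beta^2,f+\log W)\ge S(g,f)+|A|^2+2\kappa(W-1)-\kappa|\alpha|^2 .$$
*Here $A$ is the second fundamental form of the graph in $M\times\mathbb R$ of a local primitive of $\beta$.*

*Proof.* First let $v$ be arbitrary. The graph has induced metric $g'=g+\beta^2$. Its weighted mean curvature with respect to the upward normal $\nu$ is $-h$, where $h=\operatorname{div}_f(\beta^\sharp/W)$. Vertical translation has normal speed $1/W$, and its tangential part projects to $\beta^\sharp/W^2$. Translation preserves the weighted mean curvature, so
$$W\Delta'_f(1/W)+|A|^2+\operatorname{Ric}_f(\nu,\nu)=-\langle\beta,dh\rangle/W,\tag{2.3}$$
where $\Delta'_f$ is taken with respect to $g'$. The Gauss equation and the definition of $S$ give
$$S(g',f)=S(g,f)-2\operatorname{Ric}_f(\nu,\nu)-|A|^2+h^2,$$
$$S(g',f+\log W)=S(g',f)-2W\Delta'_f(1/W)+|d\log W|_{g'}^2 .$$
Therefore
$$S(g',f+\log W)\ge S(g,f)+|A|^2+2\langle\beta,dh\rangle/W .$$

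We choose $v$ to solve $h=\kappa v$. By convexity of $\beta\mapsto\sqrt{1+|\beta|^2}$,
$$\frac{\langle\beta,dh\rangle}W=\kappa\frac{\langle\beta,\beta-\alpha\rangle}W\ge\kappa\Big(W-\sqrt{1+|\alpha|^2}\Big).\tag{2.4}$$
Since $\sqrt{1+|\alpha|^2}\le1+|\alpha|^2/2$, the required inequality follows.

To solve the equation, apply the continuity method to $t\alpha$, $0\le t\le1$, starting from $v=0$. The linearization is invertible because $\kappa>0$. Evaluating the equation at the extrema of $v$ bounds $|v|$. At a maximum of $W$, (2.3) and (2.4) give
$$\kappa\Big(W-\sqrt{1+|\alpha|^2}\Big)\le\sup|\operatorname{Ric}_f| .$$
So the equation is uniformly elliptic along the path. The De Giorgi–Nash and Schauder estimates complete the argument. ∎

Let $F:M\to T=\mathbb R^n/\Gamma$ be smooth. Let $\tilde M\to M$ be the pullback of $\mathbb R^n\to T$, and let $\tilde F:\tilde M\to\mathbb R^n$ be the lift of $F$. A map *of slope* $a>0$ is a map $a\tilde F+v$ with $v\in C^\infty(M;\mathbb R^n)$. Such a map is proper, its differential descends to $M$, and it induces a map $M\to aT$ homotopic to $aF$.

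**Proposition 5.** *Let $\kappa>0$, let $N$ be a positive integer, and put $L=N^2$ and $a_l=(1+1/N)^{l/2}$. There are maps $U_0,\dots,U_L$ of positive slopes, and maps $F^{(l)}=\sum_{k\le l}c_{lk}U_k$ of slope $a_l$, with constants satisfying $\sum_kc_{lk}^2=1$, for which the following holds. Put*
$$g^{(l)}=g+\sum_{k\le l}U_k^*g_{\rm Eucl},\qquad \bar g=g^{(L)},\qquad J=\frac{dv_{\bar g}}{dv_g},\qquad \delta_l=n-|dF^{(l)}|^2_{g^{(l)}} .$$
*Let $\mathcal A$ be the second fundamental form of the graph of $(U_0,\dots,U_L)$ in $\tilde M\times\mathbb R^{n(L+1)}$. Then $J$ is a product of $n(L+1)$ functions $W_k\ge1$, and*
$$S(\bar g,f+\log J)\ge S(g,f)-\kappa|dF|_g^2+|\mathcal A|^2+2\kappa\Big(\log\frac J{a_L^n}-\frac n4+E\Big),\tag{2.5}$$
*where*
$$E=\frac1{2N}\sum_{l<L}\delta_l+\sum_k(W_k-1-\log W_k).$$
*Moreover,*
$$(F^{(l)})^*g_{\rm Eucl}\le g^{(l)}-g,\qquad \delta_l\ge\operatorname{tr}_{\bar g}g>0 .\tag{2.6}$$

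*Proof.* Apply Lemma 4 successively to the $n$ components of $dF$, updating the metric and the weight each time. The resulting forms are the components of $dU_0$ for a map $U_0$ of slope $1$. Put $F^{(0)}=U_0$.

Let $s=N^{-1/2}$. Given $F^{(l)}$, apply the lemma in the same way to the components of $s\,dF^{(l)}$. This gives a map $U_{l+1}$ of slope $sa_l$. Put
$$F^{(l+1)}=\frac{F^{(l)}+sU_{l+1}}{\sqrt{1+s^2}} .$$
The slopes and coefficients are as stated. The first inequality in (2.6) is the Cauchy–Schwarz inequality. The second follows by taking the trace and using $g^{(l)}\le\bar g$.

The total graph is a composition of hypersurface immersions whose normals are mutually orthogonal. The metric increases at each step. Hence $|\mathcal A|^2$ is at most the sum of the terms $|A|^2$ in Lemma 4. Summing the inequalities of that lemma gives
$$S(\bar g,f+\log J)\ge S(g,f)-\kappa|dF|_g^2+|\mathcal A|^2+2\kappa\sum_k(W_k-1)-\frac\kappa N\sum_{l<L}(n-\delta_l).$$
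Finally, $\log J=\sum\log W_k$ and $2\log a_L^n=nN^2\log(1+1/N)\ge nN-n/2$. This gives (2.5). ∎

## 3. Proof of Theorem 3

On a spin manifold let $\mathfrak S=P_{\rm Spin}\times_{{\rm Spin}(n)}\mathrm{Cl}_n$, where ${\rm Spin}(n)$ acts by left multiplication. This bundle has an even/odd grading, a Clifford multiplication $c$, and a Dirac operator $D$ with $D^2=\nabla^*\nabla+R/4$.

Identify $\mathrm{Cl}_n$ with $\Lambda^*\mathbb R^n$, so that left multiplication by $z\in\mathbb R^n$ is $z\wedge-\iota_z$. The operators $\hat c(z)=z\wedge+\iota_z$ anticommute with left multiplication by vectors. They therefore define parallel, odd, symmetric endomorphisms of $\mathfrak S$, with $\hat c(z)^2=|z|^2$. For a map $x$ to $\mathbb R^n$,
$$(D+\kappa\hat c(x))^2=\nabla^*\nabla+\frac R4+\kappa^2|x|^2+\kappa\sum_jc(\nabla x_j)\hat c(e_j).\tag{3.1}$$
If $x$ is an orientation-preserving local isometry, then locally $D=d+d^*$, and on $p$-forms (3.1) becomes
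$$-\Delta+\kappa^2|x|^2+\kappa(2p-n).\tag{3.2}$$

**Lemma 6.** *Suppose that $M$ is closed and spin and that $\deg F\ne0$. Let $x:\tilde M\to\mathbb R^n$ be a map of positive slope that is $1$-Lipschitz for a metric $g$ on $M$. For every $f\in C^\infty(M)$ and $\kappa>0$ there is a nonzero $\varphi\in H^1(\tilde M)$, with $|x|\varphi\in L^2$, such that*
$$\int_{\tilde M}\Big(\frac2n|d\varphi|^2+\big(S(g,f)+2\kappa^2|x|^2-4n\kappa\big)\varphi^2\Big)dv_g\le0 .$$

*Proof.* By (3.1), the odd self-adjoint operator $D+\kappa\hat c(x)$ has compact resolvent. Its index is $\deg F$, by Witten's localization argument [W], which we recall. The index is unchanged if we translate $x$, increase $\kappa$, or alter the metric on a compact set. So we may assume that $0$ is a regular value and that $x$ is a local isometry near its zeros. As $\kappa\to\infty$, the low spectrum consists of one Gaussian state at each zero. That state is even if $x$ preserves orientation there, and odd otherwise.

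Hence there is a nonzero $L^2$ section $\psi$ with $D\psi=-\kappa\hat c(x)\psi$. By (3.1), $\nabla\psi$ and $|x|\psi$ are in $L^2$. Put $\varphi=|\psi|$.

At a point, choose an orthonormal frame whose first vector is parallel to $\nabla\varphi$. Then
$$|d\varphi|^2\le|\nabla_1\psi|^2\le n\Big(|D\psi|^2+\sum_{j\ge2}|\nabla_j\psi|^2\Big).$$
It follows that
$$|\nabla\psi|^2\ge\Big(1+\frac1{2n}\Big)|d\varphi|^2-\frac12\kappa^2|x|^2\varphi^2 .$$
Pair (3.1) with $\psi$, insert this inequality, and multiply by $4$. Then apply (2.1), which holds on $\tilde M$ because $f$ is periodic. ∎

*Proof of Theorem 3.* By Nash's theorem, embed $(M,g)$ isometrically in a Euclidean space. Let $K$ bound its second fundamental form. Apply Proposition 5 with $N\ge K^2/\kappa$.

The graph gives an isometric immersion of $(\tilde M,\bar g)$ in a Euclidean space. Its mean curvature vector is the orthogonal sum of $\operatorname{tr}\mathcal A$ and a vector of length at most $K\operatorname{tr}_{\bar g}g$. Since $\operatorname{tr}_{\bar g}g\le n$, (2.6) gives
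$$\frac1n|H|^2\le|\mathcal A|^2+K^2\operatorname{tr}_{\bar g}g\le|\mathcal A|^2+2\kappa E .$$
This removes all dependence on $K$. Put
$$\Theta=\frac{|dF|_g^2}2-\frac{S(g,f)}{2\kappa},\qquad P=\Theta-\log\frac J{a_L^n}+3n .$$
For $y\in\mathbb R^n$, apply Lemma 6 to $\bar g$, $f+\log J$ and $x=F^{(L)}-y$. With (2.5) we obtain
$$\frac1n\int_{\tilde M}\big(|d\varphi|^2+|H|^2\varphi^2\big)dv_{\bar g}\le2\kappa\int_{\tilde M}\big(P-\kappa|F^{(L)}-y|^2\big)\varphi^2\,dv_{\bar g}.$$
Inequality (1.1) extends to $H^1$, because $\tilde M$ is complete and $H$ is bounded. Together with Hölder's inequality it gives
$$c\le\int_{\tilde M}\kappa^{n/2}\big(P-\kappa|F^{(L)}-y|^2\big)_+^{n/2}dv_{\bar g}.$$
Integrate in $y$ over a fundamental domain of $a_L\Gamma$, and unfold:
$$c\,a_L^n|T|\le\int_M\int_{\mathbb R^n}\kappa^{n/2}(P-\kappa|z|^2)_+^{n/2}\,dz\,dv_{\bar g}=C\int_MP_+^n\,dv_{\bar g}.$$
Here $c$ and $C$ depend only on $n$. Since $P_+^n\le n!\,e^P$ and $e^Pdv_{\bar g}=e^{3n}a_L^ne^\Theta dv_g$, the theorem follows. ∎

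## 4. An almost flat immersed region

We begin the proof of Theorem 1. We often omit the index $i$, and we pass to subsequences freely. Put $\kappa=\varepsilon_i$. In this section, constants depend only on $n$ and $\Lambda$.

Fix a smooth function $\vartheta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and has support in $[0,2)$.

### 4.1. Conformal normalization

Choose a smooth positive function $q\ge|dF|^2+R^-/\kappa$ with $\|q\|_{n/2}\le\Lambda^{2/n}+2=:V_0^{2/n}$. Solve
$$-\tfrac{4(n-1)}{n-2}\Delta w=\kappa\big(q-w^{4/(n-2)}\big)w,\qquad w>0 .$$
A smooth solution exists, because small positive constants are subsolutions and large constants are supersolutions. The metric $\hat g=w^{4/(n-2)}g$ has
$$R_{\hat g}=w^{-4/(n-2)}(\kappa q+R_g)-\kappa\ge\kappa\big(|dF|_{\hat g}^2-1\big).\tag{4.1}$$
Multiplying the equation by $w$ and using Hölder's inequality gives
$$\tfrac{4(n-1)}{n-2}\int|dw|_g^2\,dv_g+\kappa|M|_{\hat g}\le\kappa V_0^{2/n}|M|_{\hat g}^{1-2/n}.$$
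Therefore
$$|M|_{\hat g}\le V_0,\qquad\int|d\log w|_{\hat g}^2\,dv_{\hat g}=\int|dw|_g^2\,dv_g\le\kappa V_0 .\tag{4.2}$$
For the rest of this section, unmarked volumes and derivatives refer to $\hat g$.

### 4.2. A good set of definite volume

Apply Proposition 5 to $\hat g$, $f=0$ and $F$, with $N$ to be chosen below. Put $\bar f=\log J$, so that $e^{-\bar f}dv_{\bar g}=dv_{\hat g}$. Let $\phi$ solve the linear equation
$$-4\Delta^{\bar g}_{\bar f}\phi+|\mathcal A|^2\phi=2\kappa(1-\phi).$$
This is a phase field in the sense of Ambrosio and Tortorelli [AT]. The maximum principle gives $0<\phi\le1$. Multiplying by $\phi$ and integrating gives
$$\int\big(4|d\phi|_{\bar g}^2+|\mathcal A|^2\phi^2\big)dv_{\hat g}\le\kappa V_0 .\tag{4.3}$$
By (2.2), (2.5) and (4.1),
$$S(\bar g,\bar f-2\log\phi)\ge2\kappa\Big(\log\frac J{a_L^n}+E+\frac1\phi-\frac n4-\frac32\Big).$$
Apply Theorem 3 to this metric and weight, and to the $1$-Lipschitz map $F^{(L)}:M\to a_L\mathbb T^n$. The factors $J$ and $a_L^n$ cancel, leaving
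$$\int e^{-E-1/\phi}\,dv_{\hat g}\ge2c,$$
where $c=c(n)>0$ does not depend on $N$.

Choose $E_0\ge1$ with $V_0e^{-E_0}\le c$, and then fix $N\ge4E_0$. The set $\{E+1/\phi\le E_0\}$ has volume at least $c$. On this set $\phi\ge1/E_0$. Each $W_k$ is bounded there, so $J\le J_0$ for a constant $J_0$. Also
$$\frac1L\sum_{l<L}\delta_l\le\frac{2E_0}N\le\frac12 .$$
Hence there is an index $l$ such that $\delta_l\le\frac12$ on a subset $X$ of volume at least $c/N^2$. We may assume that $l$ is independent of $i$. Put $U=F^{(l)}:M\to T_1=a_l\mathbb T^n$.

On $X$, the eigenvalues of $U^*g_{\rm Eucl}$ with respect to $g^{(l)}$ lie in $[0,1]$ and have sum at least $n-\frac12$. Each is therefore at least $\frac12$. As $g^{(l)}\ge\hat g$, the Gram matrix $G=(\langle dU^a,dU^b\rangle_{\hat g})$ satisfies $G\ge\frac12I$ on $X$.

Consider the vector-valued function
$$Z=(\phi,\,J,\,G,\,\det dU).$$
It maps $X$ into a fixed compact set $\mathcal K$. This set has a fixed bounded open neighborhood $\mathcal O$ on which $\phi>1/(2E_0)$, $J<2J_0$ and $G>\frac14I$.

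On $Z^{-1}(\mathcal O)$ we have $\hat g\le\bar g\le J^2\hat g$, so all the $dU_k$ are bounded. The form $\mathcal A$ is the normal component of the vertical form $(0,\nabla^2U_0,\dots,\nabla^2U_L)$. Hence $|\nabla^2U_k|\le C|\mathcal A|$ there. Since $J$, $G$ and $\det dU$ are smooth functions of the $dU_k$, (4.3) gives
$$\int_{Z^{-1}(\mathcal O)}\big(|dZ|^2+|\nabla^2U|^2\big)\le C\kappa .\tag{4.4}$$

### 4.3. Selecting the flat metric

For a function $\zeta$ write $U_*\zeta(y)=\sum_{U(p)=y}\zeta(p)$. Suppose that $\zeta$ is smooth and compactly supported in a region where $dU$ and its inverse are bounded. Then $U_*\zeta$ is smooth, and
$$\int U_*\zeta=\int\zeta\,|\det dU|,\qquad\int|d(U_*\zeta)|\le C\int|d\zeta| .\tag{4.5}$$

The measures $\nu_i=|T_1|^{-1}Z_*(|\det dU|\,dv)$ on $\mathcal O$ have bounded mass. Let $\nu$ be a weak limit. Then $\nu(\mathcal K)>0$. For $\eta\in C_c^\infty(\mathcal O)$, (4.4), (4.5) and the Poincaré inequality on $T_1$ show that $U_*(\eta\circ Z)$ converges in $L^1$ to the constant $\int\eta\,d\nu$.

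Let $\mathcal B\Subset\mathcal O$ be a ball with $\nu(\partial\mathcal B)=0$. Approximating its indicator function from above and below shows that $U_*1_{\{Z\in\mathcal B\}}\to\nu(\mathcal B)$ in $L^1$. These functions take integer values, so $\nu(\mathcal B)$ is an integer. Consequently, any point $z_0\in\mathcal K\cap\operatorname{supp}\nu$ is an atom of some integer mass $m\ge1$. Fix such a point.

Choose $r_i\to0$ so slowly that $\kappa/r_i^2\to0$ and that the balls about $z_0$ of radii $r_i$ and $2r_i$ both have $\nu_i$-measure tending to $m$. Put
$$O=\{|Z-z_0|<2r_i\},\qquad\chi=\vartheta(|Z-z_0|/r_i)\in C_c^\infty(O).$$
Compose $U$ with a fixed linear map that changes the Gram matrix at $z_0$ into $I$ and the determinant at $z_0$ into $+1$. We still call the result $U$, and we call its target $T_0=\mathbb R^n/\Gamma$. Then $U$ is an orientation-preserving local diffeomorphism on $O$, and
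$$\sup_O|U^*g_{T_0}-\hat g|\to0,\qquad\int_O\big(|\nabla^2U|^2+|d\chi|^2+(1-\chi)^2\big)\to0,\qquad U_*1_O\to m\ \text{ in }L^1(T_0).\tag{4.6}$$
The torus $T_0$ lies in a compact family depending only on $n$ and $\Lambda$, and $m\le V_0/|T_0|$.

## 5. There is no branching

Call a sequence of open sets $Y_i$ in a flat torus $T$ *almost full* if there are Lipschitz functions $\eta_i:T\to[0,1]$, compactly supported in $Y_i$, with $\eta_i\to1$ in $W^{1,1}(T)$. By mollification, the coarea formula and Sard's theorem, such sets contain domains $K_i'$ with $|\partial K_i'|+|T\setminus K_i'|\to0$.

**Proposition 7.** *Along a subsequence there are a covering $T\to T_0$ of degree at most $m$, open sets $O_i'\subset O_i$, and injective lifts $\Psi_i:O_i'\to T$ of $U_i$ whose images are almost full.*

The proof uses only (4.6), the spin structure, and the bound $R_{\hat g}\ge-1$.

### Step 1. A harmonic oscillator on the good set

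Let $\tilde M$ be the $\Gamma$-cover induced by $U$, and let $\tilde O$ be the preimage of $O$. Regard $U$ as a proper map $\tilde M\to\mathbb R^n$. On $\tilde O$ we have the flat metric $U^*g_{\rm Eucl}$, with Laplacian $\Delta_0$. Norms and volume forms for this metric and for $\hat g$ differ by factors $1+o(1)$.

Apply the Gram–Schmidt process for $\hat g$ to the coordinate frame of $U$. The lifts of the resulting frame to the spin structure form a double cover of $O$. Let $\mathcal L$ be the associated flat real line bundle. Then $\mathfrak S|_O=\mathcal L\otimes\Lambda^*\mathbb R^n$. This bundle has a flat connection $\partial$ and a flat Dirac operator $D_0=d+d^*$. The connection forms of the frame are $O(|\nabla^2U|)$, so
$$|\nabla\xi-\partial\xi|\le C|\nabla^2U||\xi|,\qquad|D\xi-D_0\xi|\le o(1)|\partial\xi|+C|\nabla^2U||\xi| .\tag{5.1}$$

Apply the Hardy–Littlewood maximal inequality on $T_0$ to the push-forward of the integrand in (4.6). We obtain a bounded sequence $y_i\in\mathbb R^n$ such that $y_i$ has exactly $m$ preimages in $\tilde O$ and
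$$\sup_{r>0}\ r^{-n}\int_{\tilde O\cap\{|U-y_i|<r\}}\big(|\nabla^2U|^2+|d\chi|^2+(1-\chi)^2\big)\to0 .\tag{5.2}$$

For $\omega\ge1$ consider the operator
$$\omega^{-1}\big(-\Delta_0+\omega^2|U-y_i|^2\big)-n$$
on sections of $\mathcal L$ over $\tilde O$, with Dirichlet conditions. Its quadratic form is
$$\omega^{-1}\int_{\tilde O}|\partial u+\omega(U-y_i)u|^2 .$$
Since $U$ is proper, it has discrete spectrum $0\le\mu_1(\omega)\le\mu_2(\omega)\le\cdots$. The eigenvalues are continuous in $\omega$ by the min-max principle. Testing with cut-off Gaussians at the $m$ preimages of $y_i$ shows that, for each fixed $i$,
$$\mu_m(\omega)\to0\qquad\text{as }\omega\to\infty .\tag{5.3}$$

### Step 2. The spectral gap

**Claim.** *$\mu_m(1)\to0$ as $i\to\infty$.*

Suppose not. By (5.3) and continuity, along a subsequence there are a fixed $\mu\in(0,1)$ and numbers $\omega_i\ge1$ with $\mu_m(\omega_i)=\mu$. We will use the Dirac operator of the whole manifold $\tilde M$ to turn an eigensection into an odd form with almost the same Rayleigh quotient. By (3.2), that quotient is at least $2$ on odd forms.

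*Rescaling.* Multiply both metrics by $\omega_i$. Put $x=\sqrt{\omega_i}\,(U-y_i)$ and $O_r=\tilde O\cap\{|x|<r\}$. We still have $R\ge-1$, and (5.1) holds with $x$ in place of $U$. By (5.2), for each fixed $r$,
$$\int_{O_r}\big(|\nabla^2x|^2+|d\chi|^2+(1-\chi)^2\big)\to0 .\tag{5.4}$$
Let $\|\cdot\|$ denote the $L^2$ norm, and take a Dirichlet eigensection
$$-\Delta_0u+|x|^2u=(n+\mu)u,\qquad\|u\|=1 .$$
The flat manifold $\tilde O$ is isometrically immersed in $\mathbb R^n$, so (1.1) holds on it with $H=0$. The energy identity and Moser iteration give
$$\|\partial u\|+\||x|u\|+\sup|u|\le C_n .\tag{5.5}$$

Fix a large $\rho$. Define
$$B=D+1_{\{|x|<4\rho\}}\hat c(x)\ \text{ on }\tilde M,\qquad B_0=D_0+\hat c(x)\ \text{ on }\tilde O .$$
The operator $B$ is odd and self-adjoint, with domain $H^1(\tilde M;\mathfrak S)$. Put $\|\zeta\|_B^2=\|\zeta\|^2+\|B\zeta\|^2$. The Lichnerowicz formula and $R\ge-1$ give
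$$\|\zeta\|_{H^1}\le C_\rho\|\zeta\|_B .$$
This is the only use of the scalar curvature bound in this section.

*Truncation.* Let $\zeta=\zeta_i$ be any sequence with $\|\zeta\|_B$ bounded. Define $\ell_k(t)$ to be $1$ for $t\le k$, to be $2-\log t/\log k$ for $k\le t\le k^2$, and to be $0$ for $t\ge k^2$. Then
$$\int(1+|\zeta|^2)\,\big|d\,\ell_k(|\zeta|)\big|^2\le\frac{C_\rho}{\log^2k},\qquad\int\big(1-\ell_k(|\zeta|)\big)^2\le\frac C{k^2}.$$
Put $\theta=\chi\,\ell_k(|\zeta|)$, and note that $|\zeta|\le k^2$ where $\theta\neq0$. If $k=k_i\to\infty$ slowly enough, (5.4) gives
$$\int_{O_{5\rho}}\Big((1-\theta)^2+(1+|\zeta|^2)|d\theta|^2+\theta^2|\nabla^2x|^2|\zeta|^2\Big)\to0 .$$
This has two consequences:
$$\|B_0(\theta\zeta)-\theta B\zeta\|_{L^2(O_{4\rho})}\to0,\tag{5.6}$$
$$\|(1-\theta)(|u|+|\partial u|)\|_{L^2(O_{4\rho})}\to0 .\tag{5.7}$$
The first follows from (5.1) and the Leibniz rule. For the second, let $\tau$ be the product of $1-\theta$ with a cutoff in $x$ that equals $1$ on $O_{4\rho}$ and vanishes outside $O_{5\rho}$. Testing the equation for $u$ with $\tau^2u$ gives
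$$\int\tau^2|\partial u|^2\le C\int(\tau^2+|d\tau|^2)u^2 .$$
The right side tends to zero because $u$ is uniformly bounded.

*An approximate eigenvector of $B^2$.* Write $\approx$ for equality up to an error whose size, or $L^2$ norm, has $\limsup_i$ at most $C/\rho$, with $C$ independent of $\rho$. Put
$$\Phi=\vartheta(|x|/\rho)\,u\otimes1 .$$
Extended by zero, this is an even section in $H^1(\tilde M;\mathfrak S)$. By (3.2), (5.1), (5.4) and (5.5),
$$B\Phi\approx B_0\Phi,\qquad B_0^2\Phi\approx\mu\Phi\ \text{ on }\tilde O,\qquad\|\Phi\|\approx1,\qquad\|B_0\Phi\|^2\approx\mu .$$
Let $\|\zeta\|_B\le1$, and let $\theta$ be the truncation constructed above. By (5.7), (5.6) and integration by parts inside $\tilde O$,
$$\langle B\Phi,B\zeta\rangle\approx\langle B_0\Phi,\theta B\zeta\rangle\approx\langle B_0\Phi,B_0(\theta\zeta)\rangle\approx\langle B_0^2\Phi,\theta\zeta\rangle\approx\mu\langle\Phi,\zeta\rangle .$$
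The sequence $\zeta_i$ was arbitrary, so this holds uniformly for $\|\zeta\|_B\le1$.

Put $\Phi'=(1+\mu)(1+B^2)^{-1}\Phi$. In the inner product associated with $\|\cdot\|_B$,
$$\langle\Phi-\Phi',\zeta\rangle_B=\langle B\Phi,B\zeta\rangle-\mu\langle\Phi,\zeta\rangle .$$
Hence $\|\Phi-\Phi'\|_B\approx0$. The section $\xi=B\Phi'$ is odd, lies in the domain of $B$, and satisfies
$$\xi\approx B_0\Phi,\qquad B\xi=(1+\mu)\Phi-\Phi'\approx\mu\Phi .$$

*The contradiction.* Now let $\theta$ be the truncation associated with $\xi$, and put $\xi'=\vartheta(|x|/2\rho)\,\theta\xi$. This is an odd $H^1$ section with compact support in $O_{4\rho}$. By (5.7), $\xi'\approx B_0\Phi$, so $\|\xi'\|^2\approx\mu$. By (5.6),
$$\limsup_i\|B_0\xi'\|\le\mu+C/\rho .$$
On compactly supported sections, $-\Delta_0+|x|^2-n\ge0$. Since $\xi'$ has only components of degree $p\ge1$, (3.2) gives $\|B_0\xi'\|^2\ge2\|\xi'\|^2$. Thus $2\mu\le\mu^2+C/\rho$. For large $\rho$ this contradicts $0<\mu<1$, and the Claim is proved.

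### Step 3. Isolating one sheet

Return to $\omega=1$ and $x=U-y_i$. Let $u_1,\dots,u_m$ be orthonormal eigensections for the first $m$ eigenvalues. They satisfy (5.5). By the Claim, $\|\partial u_a+xu_a\|\to0$. Put
$$s_a=\pi^{n/4}e^{|x|^2/2}\chi u_a,\qquad\Pi=(s_as_b)_{a,b\le m}.$$
The products $s_as_b$ are ordinary functions, since $\mathcal L\otimes\mathcal L$ is trivial. On each $O_r$, the $s_a$ are bounded and $\partial s_a\to0$ in $L^2$. Hence $\int_{O_r}|d\Pi|\to0$.

By (4.5), $U_*\Pi$ subconverges in $L^1_{\rm loc}(\mathbb R^n)$ to a constant matrix. That matrix is $I$. Indeed,
$$\pi^{-n/2}\int_{\tilde O}e^{-|x|^2}s_as_b=\int_{\tilde O}\chi^2u_au_b\to\delta_{ab},$$
and by (5.5) the region $|x|\ge r$ contributes $O(r^{-2})$.

Say that a property holds on *most fibres* if it holds over all points outside sets whose measure in each ball of $\mathbb R^n$ tends to zero. Most fibres of $U|_{\tilde O}$ consist of $m$ points $p_1,\dots,p_m$ with $\sum_k\Pi(p_k)=I+o(1)$. The square matrix $(s_a(p_k))$ is then orthogonal up to $o(1)$. Therefore
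$$|\Pi(p_k)|=1+o(1),\qquad|\Pi(p_k)-\Pi(p_j)|=\sqrt2+o(1)\quad(j\ne k).\tag{5.8}$$

By compactness of the unit sphere, there is a matrix $\Pi_0$ of norm $1$ such that, along a subsequence, $O_1\cap\{|\Pi-\Pi_0|<\frac14\}$ has volume bounded below. Put
$$\zeta=\vartheta(4|\Pi-\Pi_0|).$$
This function is supported in $\operatorname{supp}\chi$, and $d\zeta\to0$ in $L^1(O_r)$ for each $r$. So $U_*\zeta$ subconverges to a constant.

By (5.8), most fibres contain at most one point where $\zeta\ne0$, so the constant is at most $1$. Since $\zeta=1$ on a set of definite volume, the constant equals $1$. Thus, *on most fibres, $\zeta$ equals $1+o(1)$ at one point and vanishes at the others.*

### Step 4. Closing up the sheet

Here "locally" means on each $O_r$. Exceptional fibres contribute $o(1)$ to local integrals of bounded functions, because $U_*1_O$ converges in $L^1$.

For each deck transformation $\gamma\in\Gamma$, the function $U_*(\zeta\cdot\zeta\circ\gamma)$ subconverges to a constant. By Step 3 this constant is $1$ or $0$. After a diagonal argument, for each $\gamma$ we therefore have
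$$\zeta\circ\gamma-\zeta\to0\qquad\text{or}\qquad\zeta\cdot\zeta\circ\gamma\to0$$
locally in $L^1$. The elements of the first kind form a subgroup $\Gamma'$. Translates of $\zeta$ by distinct cosets select distinct points of most fibres. Hence $[\Gamma:\Gamma']\le m$.

Put $T=\mathbb R^n/\Gamma'$ and $M'=\tilde M/\Gamma'$. Let $U':M'\to T$ and $\varpi:M'\to M$ be the induced maps. Choose $0\le b\in C_c^\infty(\mathbb R^n)$ with $\sum_{\gamma\in\Gamma'}b(\cdot+\gamma)=1$, and define
$$\zeta'=\sum_{\gamma\in\Gamma'}b(U+\gamma)\,\zeta\circ\gamma .$$
This function takes values in $[0,1]$ and descends to $M'$. Moreover $\zeta'-\zeta\to0$ locally in $W^{1,1}$. On $M'$ we therefore have
$$\int|d\zeta'|\to0,\qquad U'_*\zeta'\to1,\qquad U'_*(\zeta'^2)\to1,\qquad\int\zeta'\cdot\zeta'\circ\gamma\to0\quad(\gamma\notin\Gamma'),\tag{5.9}$$
where the two middle limits are in $L^1(T)$.

Finally, put
$$\eta=3\zeta'-(U'_*\zeta')\circ U'-(\varpi_*\zeta')\circ\varpi .$$
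Thus $\eta(p)$ is $\zeta'(p)$ minus the values of $\zeta'$ at all other points of the $U'$-fibre and of the $\varpi$-fibre through $p$. It follows that both $U'$ and $\varpi$ are injective on $O''=\{\eta>0\}$.

By this injectivity and (4.5), $\int_{O''}|d\eta|\le C\int|d\zeta'|\to0$. By (5.9), most fibres of $U'$ contain a point where $\eta=1+o(1)$. Hence $U'_*\big((2\eta-1)_+\big)\to1$ in $W^{1,1}(T)$, and the sets $U'(O'')$ are almost full. Take $O'=\varpi(O'')$ and $\Psi=U'\circ(\varpi|_{O''})^{-1}$. This proves Proposition 7. ∎

## 6. Proofs of Theorem 1 and Corollary 2

The next lemma is a version of the excision lemma of Dong and Song [DS]; see also [BC]. We give a short proof. It uses the following elementary fact: for a domain $K\subset T$ and a vector $v\in\mathbb R^n$,
$$\big|\{p\in T:\ p+[0,1]v\not\subset K\}\big|\le|T\setminus K|+|v|\,|\partial K| .\tag{6.1}$$

**Lemma 8.** *Let $Y_i$ be almost full in a flat torus $T$ of dimension $n\ge3$. For large $i$ there are connected domains $K_i\subset Y_i$ such that $|\partial K_i|+|T\setminus K_i|\to0$ and the flat length metric of $K_i$ differs from $d_T$ by $o(1)$, uniformly.*

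*Proof.* By a diagonal argument, it suffices to fix a small $t>0$ and obtain a distance error of at most $Ct$.

Partition $T$ into finitely many parallelepipeds $Q$ of diameter at most $t^2$. Say that two points at distance at most $t$ *see* each other if the segment between them lies in $Y_i$. By (6.1), the pairs at distance at most $t$ that do not see each other have measure $o(1)$. Choosing points at random, we find for large $i$ a net of points $p_Q\in Q\cap Y_i$ with two properties:

* any two net points at distance at most $t$ see each other;
* each $p_Q$ sees all of $Q$ except a set of measure $o(1)$.

Let $\varrho$ be the distance to the net in the length metric of $Y_i$. Then $\varrho\le t^2$ outside a set of measure $o(1)$. Multiplying the functions $\eta_i$ in the definition of almost fullness by $\vartheta(\varrho/t)$ shows that the sets $\{\varrho<2t\}$ are almost full. So they contain domains $K_i'$ with $|\partial K_i'|+|T\setminus K_i'|\to0$.

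Choose a finite subset of $K_i'$ that is $t$-dense for the length metric of $K_i'$. Join each of its points to the net by a path in $Y_i$ of length less than $2t$. Add all segments of length at most $t$ between net points. Attach to $K_i'$ thin tubes around these finitely many curves, and round the corners. Since $n\ge3$, the added boundary area can be made less than $1/i$. We obtain a domain $K_i\subset Y_i$ in which every point is within length $4t$ of the net.

Given two net points, divide a minimizing geodesic of $T$ between them into at most $C/t$ pieces of length at most $t/2$. Move each division point to the net point of its cell. The resulting path lies in $K_i$, and its length has increased by at most $2t^2\cdot C/t$. This proves the distance estimate, and also that $K_i$ is connected. ∎

*Proof of Theorem 1.* Use $\Psi_i$ from Proposition 7 to identify $O_i'$ with an almost full set $Y_i\subset T$, with associated functions $\eta_i$. By (4.6), $\hat g\to g_T$ uniformly on $Y_i$. In flat coordinates, the Christoffel symbols of $\hat g$ are the components of $-\nabla^2U$. So (4.2) and (4.4) give
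$$\int_{Y_i}\big(|\nabla^{g_T}\hat g|^2+|d\log w|^2\big)\le C(n,\Lambda)\,\varepsilon_i .\tag{6.2}$$

Let $b_i$ be a median of $\log w$ on $Y_i$. The two functions $\eta_i\min\{1,(\log w-b_i)_\pm\}$ each vanish on at least half of $T$, and their gradients tend to zero in $L^1$. By the Poincaré inequality, their sum $\tau_i$ tends to zero in $W^{1,1}$.

If $t_i\to0$ slowly enough, then $(\eta_i-2\tau_i/t_i)_+\to1$ in $W^{1,1}$. Hence the sets
$$Y_i\cap\{|\log w-b_i|<t_i\}$$
are almost full. Apply Lemma 8 to these sets to obtain $K_i$. Put $\Omega_i=\Psi_i^{-1}(K_i)$ and $\lambda_i=e^{2b_i/(n-2)}$. Then
$$h_i=(e^{b_i}/w)^{4/(n-2)}\hat g .$$
Property (b) follows from (6.2) and $t_i\to0$. Properties (a) and (c) follow from Lemma 8 and the uniform convergence in (b).

The map $U$ is homotopic to $F$ followed by a fixed linear isomorphism $\mathbb T^n\to T_0$, and $\Psi$ lifts $U$. This gives (d). Finally, $T$ lies in a compact family because $T_0$ does and $m$ is bounded. ∎

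*Proof of Corollary 2.* The stable norm on $H_1$ is dual to the comass norm on $H^1$. Mahler's transference theorem says that the first minimum of a lattice times the last minimum of its dual is at most $n!$. The systole bound therefore gives $n$ independent integral classes represented by closed $1$-forms of sup norm at most $2\,n!/\sigma$. These define maps $F_i$ to $\mathbb T^n$ of nonzero degree with $|dF_i|$ uniformly bounded.

It remains to treat the case in which the volumes and the norms $\|dF_i\|_p$ are bounded, with $p>n$. By Hölder's inequality, Theorem 1 applies. We have $\lambda_i^n|\Omega_i|_{g_i}\to|T|$, so the volume bound gives a positive lower bound for $\lambda_i$.

For an upper bound, fix a nonzero vector $\gamma$ in the lattice of $T$. By (6.1), the closed geodesic $z+[0,1]\gamma$ lies in $K_i$ for all $z$ outside a set of measure $o(1)$. By (d), its image under $F_i\circ\Psi_i^{-1}$ is noncontractible, so it has length at least $1$. Integrating in $z$ gives
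$$\int_{K_i}|d(F_i\circ\Psi_i^{-1})|\ge c>0 .$$
By Hölder's inequality, (b), and the scale invariance of the $n$-energy,
$$c'\le\int_{\Omega_i}|dF_i|^n\,dv_{g_i}\le\|dF_i\|_p^n\,|\Omega_i|_{g_i}^{1-n/p}.$$
Thus $|\Omega_i|_{g_i}$ is bounded below, and $\lambda_i$ is bounded above. Pass to a subsequence along which $\lambda_i$ converges, and rescale $T$. This gives the conclusions with $\lambda_i=1$.

If the Cheeger constants are bounded below, then $\min(|\Omega_i|,|M_i\setminus\Omega_i|)\le C|\partial\Omega_i|\to0$. Since $|\Omega_i|$ is bounded below, $|M_i\setminus\Omega_i|\to0$. ∎
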